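\documentclass[11pt,a4paper]{amsproc}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\UU}{U}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defeq}{\coloneqq}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[A discrete free subgroup of $\UU(\cR)$]{A discrete free subgroup of the unitary group of the hyperfinite II$_1$-factor}
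\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the unitary group of the hyperfinite II$_1$-factor contains a non-abelian free subgroup which is discrete in the $2$-norm. Hence this extremely amenable group has a non-amenable closed subgroup. More precisely, for every $\eta>0$ there is a free group of unitaries in the CAR algebra all of whose non-trivial elements have trace of modulus at most $\eta$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\cR$ be the hyperfinite II$_1$-factor, with trace $\tau$. Its unitary group $\UU(\cR)$ is a Polish group for the bi-invariant metric given by the $2$-norm. It is amenable by work of de la Harpe \cite{Harpe}, and extremely amenable by work of Giordano--Pestov \cite{GP}. A group of pairwise orthogonal unitaries in $\cR$ is amenable as well, since it generates a copy of its own group von Neumann algebra. It has been an open problem whether the same conclusion holds for a group whose elements merely stay at a definite distance from each other.

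The problem appears in the work of Carderi--Thom \cite{CT}, who found discrete free subgroups in an analogue of $\UU(\cR)$ over finite fields, where the rank metric replaces the $2$-norm. It is recorded again in \cite{ACTT}. Alekseev, Ando, Schneider and Thom \cite{AAST} give conditions under which a subgroup of an amenable topological group is amenable. They are motivated by the questions whether all closed subgroups of $\UU(\cR)$ are amenable and whether $\UU(\cR)$ has a discrete free subgroup. Several known results point towards non-discreteness. By a theorem of Thom \cite{Thom}, for every $d$ there are non-trivial words which are uniformly close to $1$ on $\UU(d)$. Commutators of freely independent unitaries contract near the identity \cite{AT}, and related contraction arguments apply in full groups \cite{ACTT}.

In this paper we settle both questions. Let $F$ be the free group on two generators. Our main result (Theorem~\ref{theorem:main}) provides, for every $\eta>0$, a homomorphism $\pi$ from $F$ to the unitary group of the CAR algebra $M_{2^\infty}\subseteq\cR$ such that
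\[
|\tau(\pi(g))|\,\leq\,\eta\qquad\text{for all } g\in F\setminus\{e\}.
\]
Thus $\pi(F)$ is a discrete free subgroup of $\UU(\cR)$ if $\eta<1$. The result is optimal in the sense that $\eta=0$ is impossible. It also implies that the unitary group of a tracial von Neumann algebra has a discrete non-abelian free subgroup if and only if the algebra is not of type~I (see Section~\ref{section:applications}).

The generators are limits of unitaries $u\exp(\ii(h+\delta S))$, where $u$ and $h$ are matrices and $S$ is a semicircular element free from them. We repeatedly replace most of the ``noise'' $\delta S$ by a large matrix. Such an approximation directly controls only finitely many words, so we need a finite criterion which controls all of them.

This criterion comes from the loop equations, or Schwinger--Dyson equations, of free Haar unitaries. Perturbations of these equations are a standard tool for matrix models and lattice gauge theory \cite{CGM,GN,Chatterjee}, where one works with bounds that grow exponentially with the length of the word. The usual loop equation pairs a letter with the other occurrences of that letter. We consider coarse versions, which pair a long subword with its other occurrences, and we estimate their failure at many places simultaneously. The central step (see Section~\ref{section:scale}) is that such an estimate improves when the scale is increased, and that it forces all words to have small trace. In Section~\ref{section:models} we show that an operator-valued form of the estimate can be checked on words of bounded length, and that it survives a reduction of the noise. The analytic input consists of the strong convergence theorem of Haagerup--Thorbj{\o}rnsen \cite{HT} and Bo\.zejko's inequality \cite{Bozejko}. The construction is completed in Section~\ref{section:main}.

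\section{Chains, chords and the cancellation norm}\label{section:preliminaries}

This section sets up the combinatorial language and proves a counting lemma.

Let $a_1,a_2$ be free generators of $F$. We call $a_1^{\pm1},a_2^{\pm1}$ \emph{letters} and write $|g|$ for the word length. The \emph{cancellation norm} $\nu(g)$ is the least number of conjugates of letters with product $g$, see \cite{BGKM}. It is subadditive and invariant under conjugation and inversion. We put
\[
\rho(g)\,\defeq\,(1+\nu(g))^2 .
\]

\begin{lemma}\label{lemma:cosets}
For all $c\in F$ and $z\in F\setminus\{e\}$, we have $\sum_{k\in\Z}\rho(cz^k)^{-1}\leq 9$.
\end{lemma}

\begin{proof}
We may assume that $z$ is cyclically reduced. We use a counting quasimorphism as in \cite{Brooks,EF}. Let $f(g)$ be the maximal number of disjoint occurrences of $z$ in the reduced word $g$, minus the corresponding number for $z^{-1}$. Then $f(g^{-1})=-f(g)$. Moreover, $|f(gh)-f(g)-f(h)|$ is at most $1$ if the product $gh$ involves no cancellation, and hence at most $3$ in general. Also $|f|\leq 3$ on conjugates of letters. Therefore $|f|\leq 6\nu$. Since $z$ is not conjugate to $z^{-1}$, we have $f(z^k)=k$.

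If $\nu(cz^k)$ and $\nu(cz^{k'})$ are at most $r$, it follows that $|k-k'|\leq 12r$. So at most $12r+1$ integers satisfy $\nu(cz^k)\leq r$, and the sum is at most $1+12\sum_{r\geq1}(1+r)^{-2}<9$.
\end{proof}

Let $\Theta$ be the graph with one vertex and two oriented loops of length one, labelled $a_1$ and $a_2$. A \emph{line} is a non-backtracking unit speed path $\gamma\colon\R\to\Theta$ which is at the vertex at integer times. At each time in $\frac12+\Z$ it reads a letter. A \emph{segment} is a line together with a non-empty bounded open interval of $\R$. The segment remembers the whole line.

\begin{definition}
Fix a set of auxiliary symbols, called \emph{blanks}. A \emph{chain} $w$ is a non-empty finite sequence of \emph{parts}, each of which is a segment or a blank. We write $j(w)$ for the number of parts, $\beta(w)$ for the number of blanks, and $|w|$ for the total length of the segments. The chain spells a word in letters and blanks. Erasing the blanks gives an element $\bar w\in F$, and we set $\rho(w)\defeq\rho(\bar w)$.
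\end{definition}

We picture the parts of $w$ on a circle, separated by $j(w)$ \emph{junctions}. A \emph{point} of $w$ is a point in the interval of one of its segments. The \emph{level} of a real number is its distance to $\Z$. A finite set of points of $w$ is \emph{generic} if their levels are pairwise distinct and differ from $0$, from $\frac12$, and from the levels of the endpoints of all segments of $w$.

Put $\kappa\defeq10^5$. A \emph{scale} is a number $\ell=2\kappa^r$ with $r\in\Z_{\geq0}$.

\begin{definition}
An \emph{$\ell$-net} of $w$ is a generic set whose points divide every segment into intervals of length at most $2\ell$, and in which any two points of the same segment are at distance at least $\ell$. An \emph{$\ell$-marked chain} is a chain with an $\ell$-net, whose points we call \emph{markers}. We denote the number of markers by $n(w)$ and call $s(w)\defeq n(w)+j(w)$ the \emph{size} of $w$.
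\end{definition}

Every chain has an $\ell$-net, and its levels can be chosen to avoid any finite set. An $\ell$-marked chain has at most $|w|+j(w)\leq3\ell s(w)$ letters and blanks, and
\begin{equation}\label{eq:size}
|w|\leq 2\ell s(w),\qquad n(w)\leq |w|/\ell+j(w),\qquad \rho(w)\leq(4\ell s(w))^2 .
\end{equation}

A \emph{chord} $[x,x']$ is an unordered pair of distinct points of $w$, of level different from $0$ and $\frac12$, with the same image in $\Theta$. A \emph{system} is a finite set of pairwise non-crossing chords with distinct endpoints. Cutting $w$ along a chord means deleting its endpoints and forming two chains: the one between the endpoints, and the concatenation of what precedes and what follows them.

A system $\cC$ cuts $w$ into $|\cC|+1$ chains, its \emph{pieces}. These are the vertices of a tree with edge set $\cC$. The \emph{outer piece} is the one containing the beginning and the end of $w$. If a piece $Q$ has valence $d(Q)$ in this tree and contains $J(Q)$ junctions of $w$, then $j(Q)=d(Q)+J(Q)$. Moreover,
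\begin{equation}\label{eq:tree}
\sum\nolimits_Q J(Q)=j(w),\qquad \sum\nolimits_Q(d(Q)-2)=-2,\qquad \nu(\bar w)\leq\sum\nolimits_Q\nu(\bar Q).
\end{equation}
The last inequality holds because $\bar w$ is a product of conjugates of the elements $\bar Q$.

Let $x,x'$ be points of $w$, lying on lines $\gamma,\gamma'$. We put $\sigma_\ell(x,x')\defeq\pm1$ if
\[
\gamma'(x'\pm t)=\gamma(x+t)\quad\text{for all $t$ in a neighbourhood of }[-(\ell-2),\ell-2],
\]
and $\sigma_\ell(x,x')\defeq0$ if this holds for neither sign. It cannot hold for both, as lines do not backtrack. The condition refers to the whole lines, so cutting does not affect it.

Let $Y$ be generic. A system is \emph{$(Y,\ell)$-admissible} if each of its chords joins a \emph{source} $x\in Y$ to a \emph{target} $x'$ with $\sigma_\ell(x,x')\neq0$. By genericity, targets do not lie in $Y$. Admissibility at one scale implies admissibility at all smaller scales. If a subset of $Y$ is a net of $w$, then it restricts to a net of each piece.

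\begin{lemma}\label{lemma:counting}
There is an absolute constant $A_0$ with the following property. If $w$ is a chain, $Y$ is a generic set, $\ell$ is a scale, and $m\geq|w|/\ell+j(w)+|Y|$, then
\[
\sum\nolimits_{\cC}\ \prod\nolimits_{Q}\rho(Q)^{-1}\,\leq\,A_0^m\rho(w)^{-1},
\]
where $\cC$ runs over the $(Y,\ell)$-admissible systems and $Q$ over the pieces of $\cC$. If $\ell=2$, then there are at most $A_0^m$ such systems.
\end{lemma}

\begin{proof}
Partition the segments into at most $2m$ intervals of length less than $\ell/2$, called cells. Given $\cC$, go through $w$ and record in order the beginnings of cells, the points of $Y$, and the targets. For each endpoint of a chord, record also whether it is the left or the right one, and for each target record the sign $\sigma_\ell$. We call the result the \emph{type} of $\cC$. It is a string of length at most $4m$ in eight symbols, so there are at most $9^{4m}$ types. Since chords do not cross, the type determines the tree of pieces and, for every source, the cell and the sign of its target.

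Fix a source, a cell and a sign, and consider the possible targets. If $\ell=2$, there is at most one, which proves the last assertion. If $\ell>2$, then the $2\ell-3$ edges around each possible target spell the same word $v$. The distance between two possible targets is thus an integer less than $\ell/2$ and a period of $v$. By the theorem of Fine--Wilf \cite{FW}, it is a multiple of the least period of $v$. Consequently, there is $z\in F\setminus\{e\}$ such that the words read from the first possible target to the various possible targets are distinct powers of $z$.

Now move a single target, keeping the type and all other targets fixed. This changes only the two adjacent pieces. For each of these, $\bar Q$ runs through conjugates of elements $cz^k$, with $c$ fixed and distinct $k$. By Lemma~\ref{lemma:cosets}, the corresponding sum of $\rho(Q)^{-1}$ is at most $9$.

By \eqref{eq:tree}, every system has a piece $Q_*$ with $\rho(Q_*)^{-1}\leq(m+1)^2\rho(w)^{-1}$. Fix the type and the position of $Q_*$ in the tree, and take $Q_*$ as the root. We sum $\prod_{Q\neq Q_*}\rho(Q)^{-1}$ over the targets one at a time, starting with the chords nearest to the root. At each stage, the only remaining factor that depends on the current target belongs to the adjacent piece further from the root. Summing this factor gives at most $9$. The total is therefore at most $9^{4m}(m+1)^3\,9^m\rho(w)^{-1}$.
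\end{proof}

\section{Loop equations and change of scale}\label{section:scale}

Let $\varphi$ be a complex function on words in letters and blanks which is invariant under cyclic permutations. We assume that on words without blanks it is given by a class function on $F$ with $\varphi(e)=1$. We evaluate $\varphi$ on a chain through the word it spells.

The systems on a chain $w$ form a basis of a commutative algebra. The product of two systems is their union if they are disjoint and their union is a system, and it is zero otherwise. We define a linear functional on this algebra, and elements $D_x^\ell$, by
\[
\langle\cC\rangle_w\,\defeq\prod_{Q\text{ piece of }\cC}\varphi(Q),\qquad\quad
D^\ell_x\,\defeq\,1+\sum_{x'\neq x}\sigma_\ell(x,x')\,[x,x'].
\]
For a closed path $w$ and the regular character $\varphi=\delta_e$, the identity $\langle D_x^2\rangle_w=0$ is the loop equation. For an $\ell$-marked chain $w$ with net $Y$, we set
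\[
\Phi(w)\,\defeq\,\Bigl\langle\prod\nolimits_{x\in Y}D_x^\ell\Bigr\rangle_w .
\]

From now on, $A$ denotes absolute constants which may change from line to line. We fix $\eps>0$ below an absolute threshold, which is determined by finitely many of these constants, and put
\[
p\,\defeq\,\eps^{104}.
\]
A \emph{cost} is a function $\lambda$ from the set of blanks to $[1,\infty)$. We write $\lambda(w)$ for the product of the costs of the blanks in $w$. We consider three conditions on a chain $w$.
\begin{itemize}
\item[$(\mathrm T)$] $|\varphi(w)|\leq1$. If $w$ has no blanks and $\bar w\neq e$, then $|\varphi(w)|\leq p/\rho(w)$.
\item[$(\mathrm H_{\ell,\lambda})$] $|\Phi(w)|\leq\lambda(w)\,\eps^{\,n(w)-200j(w)}/\rho(w)$ for every $\ell$-net of $w$.
\item[$(\mathrm H^+_{\ell,\lambda})$] $|\Phi(w)|\leq\lambda(w)\,\eps^{\,2n(w)-100j(w)}/\rho(w)$ for every $\ell$-net of $w$.
\end{itemize}
The third condition implies the second. We omit $\lambda$ when there are no blanks.

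\begin{proposition}\label{proposition:scale}
Suppose that a chain $w$ and the pieces of all systems on $w$ satisfy $(\mathrm T)$ and $(\mathrm H_{\ell,\lambda})$. Then $w$ satisfies $(\mathrm H^+_{\kappa\ell,\lambda'})$ for the cost $\lambda'\defeq\ell^2\lambda^{1/2}$.

If $w$ is a single segment of length at least $10^4\ell$, then $(\mathrm T)$ is needed only for the pieces of non-empty systems.
\end{proposition}

\begin{proof}
Let $Z$ be a $\kappa\ell$-net of $w$, and put $n\defeq|Z|$ and $j\defeq j(w)$. Choose an $\ell$-net $Y$ disjoint from $Z$ such that $Y\cup Z$ is generic. By \eqref{eq:size}, we have $|w|/\ell+|Y|\leq A(n+j)$. We multiply $\prod_{z\in Z}D_z^{\kappa\ell}$ by
\[
1\,=\,\prod\nolimits_{x\in Y}\bigl(D_x^\ell-(D_x^\ell-1)\bigr)
\]
and expand the terms $D_x^\ell-1$ into chords. For the net $Z$, this gives
\begin{equation}\label{eq:expansion}
\Phi(w)=\sum_{\cC}\pm\prod_Q W(Q),\qquad
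W(Q)\defeq\Bigl\langle\prod_{z\in Z\cap Q}D_z^{\kappa\ell}\prod_{x\in Y\cap Q}D_x^\ell\Bigr\rangle_Q ,
\end{equation}
where $\cC$ runs over the $(Y,\ell)$-admissible systems and $Q$ over the pieces of $\cC$.

Fix $\cC$. For a piece $Q$, put $m(Q)\defeq|Y\cap Q|$ and $s(Q)\defeq m(Q)+j(Q)$. The \emph{window} of $z\in Z$ is the set of points of its segment in $w$ at distance less than $\kappa\ell$ from $z$. Let $t(Q)$ be the number of $z\in Z$ whose window meets $Q$. The spacing of $Z$ and \eqref{eq:size} give
\begin{equation}\label{eq:windows}
|Z\cap Q|\,\leq\,t(Q)\,\leq\,\frac{|Q|}{\kappa\ell}+3j(Q)\,\leq\,\frac{2m(Q)}{\kappa}+4j(Q).
\end{equation}

\emph{Step 1: estimates for $W(Q)$.} First expand all factors in $W(Q)$ into chords, and let $P$ be one of the resulting pieces. If $P$ has no blanks, then $|\varphi(P)|\leq1/\rho(P)$ by $(\mathrm T)$. If it has blanks, we use $\nu(\bar P)\leq|P|+j(P)$ to write
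\[
|\varphi(P)|\,\leq\,1\,\leq\,\ell^2\exp\bigl(2|P|/\ell+2j(P)\bigr)/\rho(P).
\]
Lemma~\ref{lemma:counting} yields
\begin{equation}\label{eq:first}
|W(Q)|\,\leq\,A^{s(Q)}\ell^{2\beta(Q)}/\rho(Q).
\end{equation}

Next, expand only the factors indexed by $Z\cap Q$. The resulting pieces are $\ell$-marked by $Y$. Together they have $m(Q)$ markers and at most $j(Q)+2t(Q)$ parts. By $(\mathrm H_{\ell,\lambda})$, Lemma~\ref{lemma:counting} and \eqref{eq:windows},
\begin{equation}\label{eq:second}
|W(Q)|\,\leq\,A^{s(Q)}\lambda(Q)\,\eps^{\,m(Q)/2-1800j(Q)}/\rho(Q).
\end{equation}
Put $g_0(Q)\defeq\frac18\max\{0,m(Q)-3600j(Q)\}$. We use \eqref{eq:first} if $g_0(Q)=0$, and the geometric mean of \eqref{eq:first} and \eqref{eq:second} otherwise. In both cases,
\begin{equation}\label{eq:mean}
|W(Q)|\,\leq\,A^{s(Q)}\lambda'(Q)\,\eps^{2g_0(Q)}/\rho(Q).
\end{equation}

If $J(Q)=0$, then $Q$ has no blanks and its segments form a closed path in $\Theta$. In this case, let $W_0(Q)$ be the value of $W(Q)$ for the regular character. It is the sum of those terms in the full expansion of $W(Q)$ in which all pieces are trivial in $F$. We call $Q$ \emph{null} if $J(Q)=0$ and $W_0(Q)=0$. Each of the other terms contains a non-trivial piece, so a null piece satisfies $|W(Q)|\leq A^{s(Q)}p/\rho(Q)$ by $(\mathrm T)$ and Lemma~\ref{lemma:counting}.

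Set $g(Q)\defeq g_0(Q)+52$ if $Q$ is null, and $g(Q)\defeq g_0(Q)$ otherwise. Taking another geometric mean for null pieces, we obtain for all pieces
\begin{equation}\label{eq:gain}
|W(Q)|\,\leq\,A^{s(Q)}\lambda'(Q)\,\eps^{g(Q)}/\rho(Q).
\end{equation}

\emph{Step 2: null pieces.} Call $Q$ \emph{flat} if $J(Q)=0$, $d(Q)=2$ and $\bar Q=e$. Call $Q$ \emph{active} if it is null or not flat. We claim:
\begin{itemize}
\item[(a)] an active piece with $J(Q)=0$ and $d(Q)\leq2$ is null;
\item[(b)] the window of every $z\in Z$ meets an active piece.
\end{itemize}
A piece with $J(Q)=0$ and $\bar Q\neq e$ is null, because every way of cutting it leaves a non-trivial piece. If $J(Q)=0$ and $d(Q)=1$, then $Q$ is a single non-backtracking path with equal endpoints, so $\bar Q\neq e$. This proves (a).

Let $Q$ be flat. Its closed path lifts to a closed path in the universal covering tree of $\Theta$, consisting of two geodesics. These are therefore reverse to each other. For a point $x$ of $Q$, let $x^*$ be the other point with the same lift. A system on $Q$ has only trivial pieces if and only if all its chords are of the form $[x,x^*]$. Such chords do not cross, and by genericity we get
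\begin{equation}\label{eq:flat}
W_0(Q)\,=\prod_{z\in Z\cap Q}\bigl(1+\sigma_{\kappa\ell}(z,z^*)\bigr)\prod_{x\in Y\cap Q}\bigl(1+\sigma_\ell(x,x^*)\bigr).
\end{equation}

Suppose now that all pieces meeting the window of $z$ are flat. They contain no junction of $w$, so the window is a full interval of length $2\kappa\ell$. The endpoints of chords of $\cC$ divide it into subintervals, each of which is reflected by $x\mapsto x^*$ within its piece. Let $[y,y']\in\cC$ with $y$ in the window. The piece containing the points just before $y$ reflects them to the points just after $y'$. The piece containing the points just after $y$ reflects them to the points just before $y'$. Hence the reflections fit together to a single reflection of the whole window into one segment of $w$, which preserves images in $\Theta$. Thus $\sigma_{\kappa\ell}(z,z^*)=-1$, and the piece containing $z$ is null by \eqref{eq:flat}. This proves (b).

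\emph{Step 3: counting.} From \eqref{eq:windows} and $g_0(Q)\geq\frac6\kappa(m(Q)-3600j(Q))$, we get
\[
3t(Q)\,\leq\,g_0(Q)+13j(Q).
\]
For an active piece, we also have
\[
13j(Q)=13d(Q)+13J(Q)\,\leq\,\bigl(g(Q)-g_0(Q)\bigr)+91J(Q)+39\bigl(d(Q)-2\bigr).
\]
Indeed, this is immediate if $J(Q)\geq1$ or $d(Q)\geq3$, and otherwise it follows from (a). We sum over the active pieces. The remaining pieces have $J(Q)=0$ and $d(Q)=2$, so (b) and \eqref{eq:tree} give
\[
\sum\nolimits_Q g(Q)\,\geq\,3n-91j .
\]
Since $\sum_Qs(Q)\leq A(n+j)$, we conclude from \eqref{eq:expansion}, \eqref{eq:gain} and Lemma~\ref{lemma:counting} that
\[
|\Phi(w)|\,\leq\,A^{n+j}\lambda'(w)\,\eps^{3n-91j}/\rho(w).
\]
For $\eps\leq1/A$, this implies $(\mathrm H^+_{\kappa\ell,\lambda'})$.

Condition $(\mathrm T)$ for $w$ itself was used only in \eqref{eq:first}, for $\cC=\emptyset$ and $Q=w$. If $w$ is a single segment of length at least $10^4\ell$, then $m(w)\geq4999$, and \eqref{eq:mean} follows from \eqref{eq:second} alone.
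\end{proof}

\begin{theorem}\label{theorem:all.words}
Let $\varphi$ be a class function on $F$ with $\varphi(e)=1$, and let $\ell$ be a scale. Suppose that all chains without blanks satisfy $(\mathrm H_\ell)$. If the inequality
\begin{equation}\label{eq:small}
|\varphi(g)|\,<\,p/\rho(g)
\end{equation}
holds for all $g\neq e$ with $|g|\leq10^4\ell$, then it holds for all $g\neq e$.
\end{theorem}

\begin{proof}
Let $g$ be a shortest counterexample and put $N\defeq|g|>10^4\ell$. Then $g$ is cyclically reduced. Let $w$ be the segment $(0,N)$ on the periodic line spelling the powers of $g$. We view it as an immersed circle in $\Theta$. Every chord divides this circle into two non-backtracking closed paths, both of which are non-trivial in $F$. In particular, all pieces of non-empty systems on $w$ have fewer than $N$ letters.

Chains without blanks and with fewer than $N$ letters satisfy $(\mathrm T)$, and this class is closed under taking pieces. By Proposition~\ref{proposition:scale}, they satisfy $(\mathrm H_{\ell'})$ for all scales $\ell'\geq\ell$. Choose the scale $\ell'\geq\ell$ with
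\[
10^4\ell'\,<\,N\,\leq\,10^4\kappa\ell'.
\]
Repeated use of the last assertion of Proposition~\ref{proposition:scale} shows that $w$ satisfies $(\mathrm H_{\ell'})$, too.

Fix an $\ell'$-net of $w$. It has at least $4999$ and at most $10^4\kappa+1$ points. In the expansion of $\Phi(w)$, the empty system contributes $\varphi(g)$. For every other system, the tree of pieces has at least two leaves, and these are non-trivial words of length less than $N$. By Lemma~\ref{lemma:counting},
\[
\rho(g)\,|\varphi(g)|\,\leq\,\eps^{4799}+Ap^2\,<\,p ,
\]
which is a contradiction.
\end{proof}

\section{Semicircular perturbations}\label{section:models}

We now turn to the representations to which these estimates will be applied.

\begin{definition}
A \emph{model} consists of a unital C$^*$-algebra $C$ with a faithful tracial state $\tau$, unitaries $u_1,u_2\in C$, self-adjoint elements $h_1,h_2\in C$, and a number $\delta>0$.
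\end{definition}

Given a model, let $M$ be the reduced free product of $C$ with the algebra generated by two free standard semicircular elements $S_1,S_2$. Let $E\colon M\to C$ be the trace-preserving conditional expectation. We put
\[
X_\alpha\defeq h_\alpha+\delta S_\alpha,\qquad \pi(a_\alpha)\defeq u_\alpha\exp(\ii X_\alpha)\qquad(\alpha=1,2).
\]
Unless stated otherwise, the blanks are now formal symbols for the unitaries $\exp(\ii tX_\alpha)$ and $u_\alpha\exp(\ii tX_\alpha)$, where $t\in[0,1]$, and for their adjoints. Every chain then defines a unitary $\pi(w)\in M$, and we take $\varphi(w)\defeq\tau(\pi(w))$.

For an $\ell$-marked chain $w$ with net $Y$, we define
\[
\Psi(w)\,\defeq\,\sum_{\cC}\sigma_\ell(\cC)\,\pi(Q_0)\prod_{Q\neq Q_0}\varphi(Q)\in M,\qquad R(w)\,\defeq\,E(\Psi(w))\in C.
\]
Here $\cC$ runs over the $(Y,\ell)$-admissible systems, $\sigma_\ell(\cC)$ is the product of the signs of its chords, and $Q_0$ is its outer piece. Note that $\Phi(w)=\tau(R(w))$.

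\begin{definition}\label{definition:tame}
A model is \emph{tame} if \eqref{eq:small} holds for all $g\neq e$, and if there are a scale $\ell$ and a constant $\Lambda\geq1$ such that every $\ell$-marked chain satisfies
\[
|\Phi(w)|\leq\omega(w)/\rho(w)\quad\text{and}\quad\norm{R(w)}\leq\Lambda\,\omega(w),
\]
where $\omega(w)\defeq\Lambda^{\beta(w)}\eps^{\,2n(w)-100j(w)}$.
\end{definition}

The constants $\ell$ and $\Lambda$ will grow in the course of the construction, whereas $\eps$ stays fixed.

\subsection{Tools from free probability}

A sequence of tuples in tracial C$^*$-algebras converges \emph{strongly} to a given tuple if the traces and the norms of all $*$-polynomials converge. We use the following known facts. The first two come from the Fock space description of $M$, see \cite{NS,Shlyakhtenko}.

\begin{itemize}
\item[(F1)] Let $v=c_0S_{\alpha_1}c_1\cdots S_{\alpha_m}c_m$ with $c_i\in C$. Then $E(v)$ is a sum over the non-crossing pairings of the semicircular factors that match equal indices. A pairing contributes the product of the $c_i$ in its outer region, multiplied by the traces of the corresponding products in all other regions.

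\item[(F2)] Let $\cH_k\subseteq L^2(M)$ be the orthogonal complement of the polynomials of degree less than $k$ in $S_1,S_2$, with coefficients in $C$, in the closure of those of degree at most $k$. Let $P_k$ be the projection onto $\cH_k$. For $v$ as in (F1),
\[
P_k(v)=\sum P_k\bigl(E(v_0)S_{\alpha'_1}E(v_1)\cdots S_{\alpha'_k}E(v_k)\bigr),
\]
where the sum runs over all choices of $k$ semicircular factors, written as $v=v_0S_{\alpha'_1}v_1\cdots S_{\alpha'_k}v_k$. Each summand has $2$-norm $\prod_i\norm{E(v_i)}_2$.

Suppose that $S_\alpha=qS'_\alpha+\sqrt{1-q^2}\,S''_\alpha$, with four standard semicircular elements free from each other and from $C$. Then the conditional expectation onto the algebra generated by $C,S_1',S_2'$ acts on $\cH_k$ as $q^k$ times the isomorphism which fixes $C$ and maps $S_\alpha$ to $S'_\alpha$.

\item[(F3)] Let $C=M_d$. Then $M\cong M_d\otimes\mathcal S$, where $\mathcal S$ is generated by $2d^2$ free semicircular elements whose linear span is that of the matrix entries of $S_1,S_2$, see \cite{VDN}. Applying Bo\.zejko's inequality \cite{Bozejko} (see also \cite{BS}) to matrix entries gives
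\[
\norm{x}\,\leq\,\sqrt d\,(k+1)\norm{x}_2\qquad(x\in\cH_k).
\]

\item[(F4)] A finite free semicircular family is a strong limit of tuples of self-adjoint matrices of size $2^m$, as $m\to\infty$ \cite{HT}. By functional calculus, the canonical generators of $C^*_r(F)$ are a strong limit of pairs of unitary matrices of these sizes. By the isomorphism in (F3), for $C=M_d$ there are self-adjoint $G_{1,m},G_{2,m}\in M_d\otimes M_{2^m}$ such that $(M_d\otimes1,G_{1,m},G_{2,m})$ converges strongly to $(M_d,S_1,S_2)$.
\end{itemize}

We combine (F1) and (F2) with the Dyson series
\[
\mathrm e^{\ii t(h+\delta S)}=\sum_{m\geq0}(\ii\delta)^m\!\!\int\limits_{0<t_1<\dots<t_m<t}\!\!\mathrm e^{\ii t_1h}S\,\mathrm e^{\ii(t_2-t_1)h}S\cdots S\,\mathrm e^{\ii(t-t_m)h}\,\mathrm dt_1\cdots\mathrm dt_m .
\]
A \emph{site} of an $\ell$-marked chain $w$ is an occurrence of a letter or a blank, together with a time in its exponential factor. The sites are ordered along $w$ and have total Lebesgue measure at most $3\ell s(w)$. To \emph{cut $w$ at a site}, we factor the letter or blank at that time into two blanks and separate the chain between them. In the case of a letter, its segment is divided at the corresponding point of $\frac12+\Z$. The result is a pair of $\ell$-marked chains. The total number of markers is unchanged, that of parts grows by at most $3$, and that of blanks by at most $2$.

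A \emph{noise chord} joins two sites with the same index $\alpha$ and has weight $\pm\delta^2\,\mathrm dt\,\mathrm dt'$, with the sign given by the Dyson series. An ordinary chord has weight $\sigma_\ell(x,x')$. A \emph{diagram} consists of an admissible system and finitely many noise chords, such that no two chords of either kind cross.

By (F1), $R(w)$ is the sum and integral over all diagrams of the following quantity: the product of the weights, times the product of the elements of $C$ along the outer region, times the traces of the corresponding products along the other regions. This expansion converges absolutely in norm, at a rate depending only on $\delta$, $\ell$ and $s(w)$.

\subsection{The initial model}

The function $\delta\mapsto\tau(\exp(\ii\delta S_1))$ equals $J_1(2\delta)/\delta$, where $J_1$ is the Bessel function. It therefore has a positive zero.

\begin{lemma}\label{lemma:initial}
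Let $C=C^*_r(F)$ with canonical generators $u_1,u_2$, let $h_1=h_2=0$, and let $\delta$ be such a zero. This model is tame, with $\ell=2$ and $\Lambda=1$.
\end{lemma}

\begin{proof}
Put $N\defeq C^*(S_1,S_2)$ and $v_\alpha\defeq\exp(\ii\delta S_\alpha)$, and identify $a_\alpha$ with $u_\alpha v_\alpha$. Then $a_1,a_2$ are Haar unitaries, free from each other and from $N$. In particular, $\varphi=\delta_e$ on $F$. Moreover, the algebras $fNf^{-1}$, $f\in F$, are free, and a product of letters and elements of $N$ has trace zero unless its letters multiply to $e$.

Let $w$ be a $2$-marked chain with $n$ markers and $j$ parts. If $n<6j$, then $\rho(w)\norm{R(w)}\leq A^j\leq\eps^{2n-100j}$ by \eqref{eq:size} and the last assertion of Lemma~\ref{lemma:counting}. It remains to show that $R(w)=0$ if $n\geq6j$. For this we prove that $\tau(\Psi(w)g)=0$ for every reduced word $g$ in $u_1,u_2$.

We represent $\pi(w)g$ by a closed path in $\Theta$ with elements of $N$ inserted at visits to the vertex. Join both ends of each segment to the vertex by arcs which do not cross the midpoint of an edge. A blank becomes an insertion together with at most one edge. Using $u_\alpha=a_\alpha v_\alpha^{-1}$, the word $g$ becomes a single non-backtracking arc with insertions. We call the added arcs \emph{foreign}. The segments and foreign arcs are separated by at most $3j+1$ break points.

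On this closed path, we have $\tau(\Psi(w)g)=\langle\prod_xD^2_x\rangle$, where $x$ runs over the markers and $D_x^2$ involves only targets in the segments. Let $L_x$ be the analogous signed sum of chords from $x$ to the foreign arcs. We claim that
\begin{equation}\label{eq:loop}
\langle(D^2_x+L_x)\,\cC\rangle\,=\,0
\end{equation}
for every system $\cC$ with no chord at the level of $x$. Suppose that $x$ lies over the loop $a_\alpha$. Let $\partial$ be the derivation with $\partial a_\alpha=1\otimes a_\alpha$ which vanishes on the algebra generated by $N$ and the other generator. Then $(\tau\otimes\tau)\circ\partial=0$, as one sees on reduced words in this free product. Up to a common sign, the terms of $D_x^2+L_x$ within the piece containing $x$ are exactly the terms of this identity for that piece. This proves \eqref{eq:loop}.

Writing $D_x^2=(D_x^2+L_x)-L_x$, we obtain
\[
\tau(\Psi(w)g)\,=\,(-1)^n\Bigl\langle\prod\nolimits_xL_x\Bigr\rangle .
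\]
Consider a system in this product. It has $n+1$ pieces. In a piece without break points, the sides lie alternately in segments and in foreign arcs, so its valence is even. Hence there are at most $3j+1$ leaves, and thus at most $3j-1$ pieces of valence at least three. Since $n+1>6j$, some piece has valence two and no break point. One of its sides runs between two markers, so it has length at least $2$ and no insertions. The other side lies in one foreign arc.

This piece has trace zero unless the two sides are reverse to each other. In that case the foreign side has length at least $2$, so it lies in the arc of $g$ and contains a whole closed edge. It therefore passes at least one vertex with an insertion. The insertion at such a vertex is $v_\alpha^{\pm1}$, or $v_\alpha^{-1}v_{\alpha'}$ with $\alpha\neq\alpha'$, and so it has trace zero. The piece is thus a non-empty product of trace zero elements from distinct algebras $fNf^{-1}$. Its trace vanishes by freeness.
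\end{proof}

\subsection{Passing to matrices}

The next lemma reduces estimates for $R$ to chains of bounded size.

\begin{lemma}\label{lemma:splitting}
There is a constant $c$, depending only on $\ell$ and $\delta$, such that in every model and for every $\ell$-marked chain $w$ of size $s\geq2$,
\[
\norm{R(w)}\,\leq\,cs^4\sup\prod\nolimits_i\norm{R(w_i)} .
\]
The supremum runs over families of at most four $\ell$-marked chains such that $s(w_i)\leq s/2+4$ for all $i$, and
\begin{gather*}
n(w)-2\leq\sum n(w_i)\leq n(w),\qquad j(w)\leq\sum j(w_i)\leq j(w)+12,\\
\sum\beta(w_i)\leq\beta(w)+8 .
\end{gather*}
\end{lemma}

\begin{proof}
View $w$ as a linear sequence. Define the mass of an interval to be the number of markers and junctions in its interior. Choose a place $o$ which divides $w$ into two chains of mass at most $s/2$. We take it to be a junction, or a point whose level differs from $0$, $\frac12$ and the levels of the markers. A chord of either kind which encloses $o$ is called \emph{large} if it encloses mass greater than $s/2$, and \emph{small} otherwise.

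In any diagram, the chords enclosing $o$ are nested. We sort the diagrams by their innermost large chord $f$ and their outermost small chord $f'$, either of which may be absent. Suppose first that both are present. Let $w_0$ be the chain outside $f$ and $w_3$ the chain inside $f'$. Let $w_1$ and $w_2$ be the chains between $f$ and $f'$, to the left and to the right of $o$. No chord joins $w_1$ to $w_2$. Apart from this, the diagram consists of arbitrary diagrams on the four chains. Hence the total contribution is the product of the weights of $f$ and $f'$ with
\[
R(w_0)\,\tau\bigl(R(w_1)R(w_2)\bigr)\,\tau\bigl(R(w_3)\bigr).
\]
If $f'$ is absent, then $w_1$ and $w_2$ extend to $o$ and the last factor is omitted. If $f$ is absent, then $w_1$ and $w_2$ extend to the ends of $w$, and the first two factors are replaced by $R(w_1)R(w_2)$.

Each of these chains has mass at most $s/2$. They arise from at most four cuts, which delete at most two markers. This gives the stated inequalities. Finally, the absolute weights of all possible chords have sum and integral at most a constant times $s^2$.
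\end{proof}

\begin{proposition}\label{proposition:matrices}
Consider a tame model, with $\ell,\Lambda,\omega$ as in Definition~\ref{definition:tame}. Suppose that its tuple $(u_1,u_2,h_1,h_2)$ is the strong limit of the tuples of a sequence of models with the same $\delta$. Then all but finitely many of these models satisfy \eqref{eq:small} for all $g\neq e$, and
\begin{equation}\label{eq:approximate}
|\Phi(w)|\leq2^{s(w)}\omega(w)/\rho(w),\qquad\norm{R(w)}\leq\Lambda\,2^{s(w)}\omega(w)
\end{equation}
for all $\ell$-marked chains $w$.
\end{proposition}

\begin{proof}
Let $L\geq84$ be a large number, to be chosen in terms of $\ell,\Lambda,\delta,\eps$ only. Chains of size at most $L$ give rise to finitely many formal expressions $\Psi(w)$, up to the parameters $t\in[0,1]$ of the blanks. By the diagram expansion and strong convergence, $\Phi(w)$ and $\norm{R(w)}$ converge along the sequence to their values in the tame model. The norms of the $X_\alpha$ are bounded, so these functions of the parameters are equicontinuous and the convergence is uniform. Hence all but finitely many models satisfy
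\begin{equation}\label{eq:local}
|\Phi(w)|\leq2\omega(w)/\rho(w),\qquad\norm{R(w)}\leq2\Lambda\,\omega(w)\qquad(s(w)\leq L),
\end{equation}
as well as \eqref{eq:small} for $0<|g|\leq10^4\ell$. Fix such a model.

Put $r(w)\defeq\norm{R(w)}/(2^{s(w)}\omega(w))$. We show by induction on $s=s(w)$ that
\[
r(w)\leq\Lambda,\qquad\text{and}\qquad r(w)\leq s^{-10}\ \text{ if } s\geq L/7 .
\]
For $s\leq L$, this follows from $r(w)\leq2\Lambda2^{-s}$, provided $L$ is large. Let $s>L$, and consider a family as in Lemma~\ref{lemma:splitting}. Its members have size at most $s/2+4<s$, and their sizes add up to at least $s-2$. Thus two of them have size at least $s/7$. Furthermore,
\[
\prod\nolimits_i2^{s(w_i)}\omega(w_i)\,\leq\,2^{12}\Lambda^8\eps^{-1204}\cdot2^{s}\omega(w).
\]
It follows that
\[
r(w)\,\leq\,c\,2^{12}\Lambda^{10}\eps^{-1204}\,s^4(s/7)^{-20}\,\leq\,s^{-10}
\]
if $L$ is large. This completes the induction.

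For $s>L$ we may also assume that $\rho(w)\leq(4\ell s)^2\leq s^{10}$. Since $|\Phi(w)|\leq\norm{R(w)}$, this gives \eqref{eq:approximate} for $s>L$, while \eqref{eq:local} gives it for $s\leq L$. As $2\eps\leq1$, the first inequality of \eqref{eq:approximate} implies $(\mathrm H_\ell)$ for all chains without blanks. By Theorem~\ref{theorem:all.words}, \eqref{eq:small} holds for all $g\neq e$.
\end{proof}

\subsection{Reducing the noise}

We now move part of the semicircular elements into the coefficient algebra. Put $q\defeq\sqrt3/2$.

\begin{proposition}\label{proposition:noise}
Consider a model with $C=M_d$ which satisfies the conclusion of Proposition~\ref{proposition:matrices}. Let $C'$ be the reduced free product of $C$ with the algebra generated by two free standard semicircular elements $S_1',S_2'$. Then the model over $C'$ given by
\[
u'_\alpha\defeq u_\alpha,\qquad h'_\alpha\defeq h_\alpha+q\delta S'_\alpha,\qquad\delta'\defeq\delta/2
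\]
is tame.
\end{proposition}

\begin{proof}
Let $S''_\alpha$ be the semicircular elements of the new model, and realize the old ones as $S_\alpha=qS'_\alpha+\frac12S''_\alpha$. Then both models have the same $X_\alpha$, $\varphi$, $\Phi$ and $\Psi$. Only the conditional expectation changes, from $E$ to the expectation $E'$ onto $C'$. Below, $R$, $P_k$ and $\cH_k$ refer to the old model.

Let $w$ be an $\ell$-marked chain of size $s$. Cutting $w$ at $k$ sites gives chains $w_0,\dots,w_k$. These sites all lie in the outer piece of an admissible system exactly when that system is a union of admissible systems on $w_0,\dots,w_k$. By (F2) and the Dyson series, $P_k\Psi(w)$ is therefore the integral of
\[
\pm(\ii\delta)^kP_k\bigl(R(w_0)S_{\alpha_1}R(w_1)\cdots S_{\alpha_k}R(w_k)\bigr)
\]
over all increasing $k$-tuples of sites, where $\alpha_1,\dots,\alpha_k$ are their indices. From \eqref{eq:approximate}, we get
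\[
\norm{P_k\Psi(w)}_2\,\leq\,\frac{(3\delta\ell s)^k}{k!}\,\Lambda^{k+1}\bigl(8\Lambda^2\eps^{-300}\bigr)^k\,2^s\omega(w).
\]
We have $s^k/k!\leq3^s$ and $\rho(w)\leq16\ell^24^s$, and we may assume that $24\eps\leq1$. Hence there is $c\geq1$, independent of $k$ and $w$, such that
\begin{equation}\label{eq:chaos}
\norm{P_k\Psi(w)}_2\,\leq\,c^{k+1}\Lambda^{\beta(w)}\eps^{\,n(w)-200j(w)}/\rho(w).
\end{equation}

We will reduce the constant $c$ by changing the scale. Fix $k$ and $y\in\cH_k$ with $\norm{y}_2=1$. Adjoin $y$ as a new blank of cost $c^{k+1}$, and give all other blanks the cost $\Lambda$. Denote this cost by $\lambda$, and extend $\varphi$ by taking traces of products. Consider the class of chains in which $y$ occurs at most once. It is closed under taking pieces.

All chains in this class satisfy $(\mathrm T)$, by \eqref{eq:small} and since $|\tau(vy)|\leq1$ for unitaries $v$. They also satisfy $(\mathrm H_{\ell,\lambda})$. For chains without $y$ this follows from \eqref{eq:approximate}, and for $y$ alone it is clear. Every other chain is a cyclic permutation of some $wy$. Then $\Phi(wy)=\tau(\Psi(w)y)$, and \eqref{eq:chaos} applies because $\cH_k$ is self-adjoint.

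We apply Proposition~\ref{proposition:scale} repeatedly. After $r\geq1$ steps, the class satisfies $(\mathrm H^+_{\ell_r,\lambda_r})$, where $\ell_r\defeq\kappa^r\ell$ and $\lambda_r\defeq\ell_r^4\lambda^{2^{-r}}$. Choose $r\geq1$ such that $qc^{2^{-r}}<1$. This choice does not depend on $k$ or $y$.

Let $w$ be an $\ell_r$-marked chain without $y$, and put
\[
\omega'(w)\,\defeq\,(\ell_r^4\Lambda)^{\beta(w)}\eps^{\,2n(w)-100j(w)}.
\]
Then $|\Phi(w)|\leq\omega'(w)/\rho(w)$. Applying $(\mathrm H^+_{\ell_r,\lambda_r})$ to $wy$ and taking the supremum over $y$, we also obtain
\[
\norm{P_k\Psi(w)}_2\,\leq\,\ell_r^4\eps^{-100}c^{(k+1)2^{-r}}\omega'(w).
\]
By (F2) and (F3),
\[
\norm{E'(\Psi(w))}\,\leq\,\sum_{k\geq0}q^k\norm{P_k\Psi(w)}\,\leq\,\sqrt d\,\ell_r^4\eps^{-100}\sum_{k\geq0}(k+1)\,q^kc^{(k+1)2^{-r}}\,\omega'(w).
\]
The series converges by the choice of $r$. Hence the new model is tame at the scale $\ell_r$, with a sufficiently large constant in place of $\Lambda$.
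\end{proof}

\section{Construction of the free subgroup}\label{section:main}

\begin{theorem}\label{theorem:main}
For every $\eta>0$, there is a homomorphism $\pi\colon F\to\UU(M_{2^\infty})$ such that
\[
|\tau(\pi(g))|\,\leq\,\frac{\eta}{(1+\nu(g))^2}\qquad\text{for all }g\in F\setminus\{e\}.
\]
\end{theorem}

\begin{proof}
Choose $\eps$ so small that the previous results apply and $p\leq\eta$. We construct a sequence of models over matrix algebras $M_{d_m}$, with each $d_m$ a power of two, all of which satisfy the conclusion of Proposition~\ref{proposition:matrices}.

Lemma~\ref{lemma:initial}, (F4) and Proposition~\ref{proposition:matrices} provide the first one. It has unitaries $u_1,u_2\in M_{d_1}$, self-adjoint elements $h_\alpha^{(1)}=0$, and some parameter $\delta_1$. Suppose that the $m$-th model has been constructed. We apply Proposition~\ref{proposition:noise} to it, approximate $S_1',S_2'$ by means of (F4), and apply Proposition~\ref{proposition:matrices} again. This gives the next model, over an algebra $M_{d_{m+1}}$ which contains $M_{d_m}$ as a proper unital subalgebra. It has the same unitaries $u_\alpha$, and
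\[
h_\alpha^{(m+1)}=h_\alpha^{(m)}+q\delta_mG_\alpha^{(m)},\qquad\norm{G_\alpha^{(m)}}\leq3,\qquad\delta_{m+1}=\delta_m/2 .
\]

The elements $h_\alpha^{(m)}$ thus converge in norm to self-adjoint elements $h_\alpha$ of the inductive limit $M_{2^\infty}$. Define $\pi(a_\alpha)\defeq u_\alpha\exp(\ii h_\alpha)$, and let $\varphi_m$ be the trace function of the $m$-th model. The map $x\mapsto\exp(\ii x)$ is $1$-Lipschitz on self-adjoint elements. Hence, for every $g\in F$,
\[
|\tau(\pi(g))-\varphi_m(g)|\,\leq\,|g|\Bigl(\max\nolimits_\alpha\norm{h_\alpha-h_\alpha^{(m)}}+2\delta_m\Bigr)\,\longrightarrow\,0\qquad(m\to\infty).
\]
Since $|\varphi_m(g)|<p/\rho(g)$ for all $m$ and all $g\neq e$, the theorem follows.
\end{proof}

\begin{corollary}\label{corollary:main}
For every $c<\sqrt2$, the group $\UU(\cR)$ contains a free subgroup of rank two whose distinct elements are at distance at least $c$ in the $2$-norm. In particular, $\UU(\cR)$ has a non-amenable closed subgroup.
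\end{corollary}

\begin{proof}
The tracial completion of $M_{2^\infty}$ is $\cR$. With $\pi$ as in Theorem~\ref{theorem:main}, we have
\[
\norm{\pi(g)-\pi(h)}_2^2\,=\,2-2\operatorname{Re}\tau(\pi(g^{-1}h))\,\geq\,2-2\eta\qquad(g\neq h).
\]
For small $\eta$, this shows that $\pi$ is injective and has the required separation. Discrete subgroups of Hausdorff topological groups are closed.
\end{proof}

\section{Further consequences and questions}\label{section:applications}

By \cite[Section~5]{AAST}, amenability of a topological group is inherited by amenably embedded subgroups and by well-placed subgroups. The free group of Corollary~\ref{corollary:main} therefore has neither property in $\UU(\cR)$. In contrast, $F$ is well-placed in the unitary group of its own group von Neumann algebra \cite[Section~8]{AAST}.

Combining our construction with the almost laws of \cite{Thom}, we can decide the existence of discrete free subgroups for all tracial von Neumann algebras.

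\begin{corollary}
Let $N$ be a von Neumann algebra with a faithful normal tracial state. The following are equivalent.
\begin{itemize}
\item[$(1)$] $\UU(N)$ has a non-abelian free subgroup which is discrete in the $2$-norm.
\item[$(2)$] $N$ is not of type {\rm I}.
\end{itemize}
\end{corollary}

\begin{proof}
(2)$\Longrightarrow$(1). There is a non-zero central projection $z$ such that $zN$ is of type II$_1$. Then $zN$ contains a unital copy of $M_{2^\infty}$, on which the normalized trace restricts to the unique tracial state. For $\eta<1$, the map $g\mapsto\pi(g)+(1-z)$ is an injective homomorphism with discrete image.

(1)$\Longrightarrow$(2). Suppose that $N$ is of type I, and let $\theta>0$. Choose $d$ such that the homogeneous summands of degree greater than $d$ have total trace at most $\theta^2$. By \cite{Thom}, there is $g\in F\setminus\{e\}$ with $\norm{g(u,v)-1}\leq\theta$ for all $u,v\in\UU(d)$. The same then holds in all smaller dimensions. Hence $\norm{g(u,v)-1}_2\leq3\theta$ for all $u,v\in\UU(N)$, which excludes (1).
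\end{proof}

\begin{remark}
Let $\pi$ be as in Theorem~\ref{theorem:main} and let $g\neq e$. By Lemma~\ref{lemma:cosets}, we have $\sum_{k\neq0}|\tau(\pi(g^k))|\leq8\eta$. So the spectral measure of $\pi(g)$ has a continuous density with respect to Haar measure, which differs from $1$ by at most $8\eta$. On the other hand, every fixed point of a transformation is fixed by all its powers. Our characters are not regular, so they do not count fixed points of a measure preserving action. In particular, the construction does not address the question in \cite{CT,ACTT} about discrete free subgroups of the full group of the hyperfinite equivalence relation.
\end{remark}

Tensor products and induction from subgroups of finite index preserve the bound $|\tau(\pi(g))|\leq\eta<1$ for non-trivial elements. Thus every group which virtually embeds into a finite product of countable free groups is isomorphic to a discrete subgroup of $\UU(\cR)$.

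\begin{question}
Which countable groups are isomorphic to discrete subgroups of $\UU(\cR)$? Is this the case for the fundamental group of a closed surface of genus two?
\end{question}

\end{document}
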